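\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{enumerate}

\newtheorem{defin}{{\bf Definition}}[section]
\newtheorem{thm}[defin]{{\bf Theorem}}
\newtheorem{lem}[defin]{{\bf Lemma}}
\newtheorem{rem}[defin]{{\bf Remark}}
\newtheorem{cor}[defin]{{\bf Corollary}}

\newcommand{\age}{{\mathrm{Age}}}
\newcommand{\aut}{{\mathrm{Aut}}}
\newcommand{\tp}{{\mathrm{tp}}}
\newcommand{\m}[1]{\mathbf{#1}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\J}{\mathcal{J}}

\begin{document}

\title[Ramsey expansions in finite languages]{Ramsey expansions in finite languages for homogeneous edge-coloured directed graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bodirsky, Pinsker and Tsankov asked whether every homogeneous structure in a finite relational language has a homogeneous Ramsey expansion in a finite relational language. This holds for directed graphs, by a case analysis of Cherlin's classification. It was recently refuted in arity four, and it is open for binary languages.

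We give a positive answer for every binary homogeneous structure whose age is defined by forbidden triangles. The proof uses no classification, and it allows orders, equivalence relations and algebraicity. Finitely many relations of arity at most four always suffice, and the expansion has the expansion property, so it describes the universal minimal flow. Under strong amalgamation, an arbitrary family of Henson constraints may be added.
\end{abstract}

\maketitle

\section{Introduction}

By the work of Kechris, Pestov and Todor\v{c}evi\'{c} \cite{KPT} and of Nguyen Van Th\'e \cite{NVT}, the universal minimal flow of the automorphism group of a homogeneous structure can be read off from a suitable Ramsey expansion. Jasi\'nski, Laflamme, Nguyen Van Th\'e and Woodrow \cite{JLNW} found such an expansion for each homogeneous directed graph in Cherlin's list \cite{Ch}. In every case finitely many new relations were enough. Whether this is so for all homogeneous structures in finite relational languages is a problem of Bodirsky, Pinsker and Tsankov \cite{BPT}.

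The answer is now known to be negative. After the $\omega$-categorical examples of \cite{EHN} and \cite{BHJN}, Bodirsky, Hubi\v{c}ka and Kone\v{c}n\'y \cite{BHK} found a counterexample with a relation of arity four; see also \cite{CFKP}. They ask what happens for binary languages \cite[Question 1]{BHK}, that is, for directed graphs with finitely many colours on the vertices and edges. No classification of these structures is available.

The purpose of this paper is to answer their question for all binary structures defined by forbidden triangles. These include the normal representations of finite relation algebras in the sense of Hirsch \cite{Hi}. Ramsey expansions have been found for several families of this kind: metric spaces with a prescribed set of distances \cite{HKNS}, the known metrically homogeneous graphs \cite{A+}, lattice-valued ultrametric spaces \cite{Br} and semigroup-valued metric spaces \cite{Ko}. These proofs use the theorem of Hubi\v{c}ka and Ne\v{s}et\v{r}il \cite{HN} together with an explicit procedure for completing partial structures. Here we assume only that amalgams exist.

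\bigskip

We first fix the terminology. Structures are countable and relational, and $[k]=\{1,\ldots,k\}$. A structure is \emph{homogeneous} if every isomorphism between finite substructures extends to an automorphism. The \emph{Ramsey degree} of $\m A$ in a class $\K$ is the least $d$, if there is one, with the following property: for all $\m B\in\K$ and $r$ there is $\m C\in\K$ such that every $r$-colouring of the embeddings of $\m A$ in $\m C$ takes at most $d$ values on the embeddings into some copy of $\m B$. The class is \emph{Ramsey} if all these degrees are $1$, and a homogeneous structure is Ramsey if its age is.

An expansion $\m M^*$ of $\m M$ is \emph{precompact} if every member of $\age(\m M)$ has finitely many expansions in $\age(\m M^*)$. It has the \emph{expansion property} if for every $\m A\in\age(\m M)$ there is $\m B\in\age(\m M)$ such that, within $\age(\m M^*)$, all expansions of $\m A$ embed in all expansions of $\m B$. We use the following result.

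\begin{thm}[{\cite[Theorem 8.14]{Z}, \cite{NVT}}]\label{thm:zucker}
Let $\m M$ be homogeneous, and suppose that all Ramsey degrees in $\age(\m M)$ are finite. Then $\m M$ has a precompact homogeneous Ramsey expansion $\m M^*$ with the expansion property. For any such expansion, the universal minimal flow of $\aut(\m M)$ is the closure of the orbit of $\m M^*$ under the logic action.
\end{thm}

A language is \emph{binary} if its relations have arity at most two. A class $\K$ is \emph{defined by forbidden triangles} if a finite structure belongs to $\K$ exactly when all its substructures with at most three vertices do. Our main result is the following.

\begin{thm}\label{thm:main}
Let $\m M$ be homogeneous in a finite binary language, and suppose that $\age(\m M)$ is defined by forbidden triangles. Then $\m M$ has an expansion by finitely many relations of arity at most four which is homogeneous, is Ramsey and has the expansion property.
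\end{thm}

Larger constraints of the kind that occur in Henson's directed graphs can be added. Let $\K_0$ be a class in a binary language. A set $H$ of two-vertex structures is \emph{removable} if, in any member of $\K_0$, the relations between any two given vertices can be redefined so that the structure stays in $\K_0$ and the pair is not isomorphic to a member of $H$. An \emph{$H$-clique} is a finite structure all of whose two-vertex substructures are isomorphic to members of $H$.

\begin{thm}\label{thm:henson}
Let $\K_0$ be a strong amalgamation class in a finite binary language, defined by forbidden triangles. Let $H$ be removable and let $\mathcal F$ be any family of $H$-cliques. Then the members of $\K_0$ which embed no member of $\mathcal F$ form an amalgamation class, and its Fra\"iss\'e limit satisfies the conclusion of Theorem \ref{thm:main}.
\end{thm}

Consequently, every first-order reduct of one of these structures to a finite language has a homogeneous Ramsey expansion in a finite language. We do not settle the question of \cite{BHK} for arbitrary binary structures; Section \ref{section:conclusion} explains what is missing.

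The strategy is as follows. We colour an orbit of $k$-tuples and name points one after another. Each tuple eventually falls into a suborbit with a smaller age, where an induction hypothesis applies. A recurrence argument lets us name the points so that the colouring behaves in the same way at all these moments. For a given tuple, the moment is detected by two of its entries. Comparing two such pairs involves four entries, which gives the bound on the arity.

Induction on the ages of orbits goes back to the work of El-Zahar and Sauer on indivisibility \cite{ES}. Recording the moments at which an age drops is familiar from the study of big Ramsey degrees, see \cite{Z2}.

\section{Homogeneous Edge-Coloured Directed Graphs}\label{section:sorts}

Let $\m M$ be homogeneous in a finite binary language and let $G=\aut(\m M)$. For a finite set $D\subseteq M$, let $G_D$ be its pointwise stabilizer. We write unions of parameter sets and concatenations of sequences by juxtaposition. The \emph{type} $\tp(v)$ of a finite tuple $v$ is its $G$-orbit; entries may repeat. Since the language is binary, homogeneity takes the following form.

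\begin{enumerate}
\item[(H)] Let $(v_a)$ and $(w_a)$ be finite families of tuples, with $w_a\in G_Dv_a$ and $\tp(v_a,v_b)=\tp(w_a,w_b)$ for all $a,b$. Then some $g\in G_D$ sends every $v_a$ to $w_a$.
\end{enumerate}

A \emph{sort over $D$} is an orbit $R$ of $G_D$ on some $M^k$. A \emph{copy} of a finite set $B\subseteq R$ is a set $gB$ with $g\in G_D$. By (H), the copies are the images of $B$ under the maps into $R$ which preserve the types of pairs. For a nonempty $J\subseteq[k]$, the subtuple $v_J$ is a \emph{face} of $v$, and $R_J=\{v_J:v\in R\}$ is again a sort over $D$. Put
\[
S(R,R')=\{\tp(v,w):v\in R,\ w\in R'\},\qquad S(R)=S(R,R),
\]
and $S_D(v,w)=S(G_Dv,G_Dw)$. For a single point $d$, the set $S_d(v,w)$ depends only on $\tp(d,v)$ and $\tp(d,w)$.

For the rest of this section, $\age(\m M)$ is defined by forbidden triangles.

\begin{lem}\label{lem:triangles}
\begin{enumerate}[(i)]
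\item Let $(R_a)$ be a finite family of sorts over $D$, and let $v_a$ be tuples with $\tp(v_a,v_b)\in S(R_a,R_b)$ for all $a,b$. Then there is $g\in G$ with $gv_a\in R_a$ for all $a$. If $D_0\subseteq D$ and $R_a\subseteq G_{D_0}v_a$ for all $a$, we can take $g\in G_{D_0}$.
\item $S_{DD'}(v,w)=S_D(v,w)\cap S_{D'}(v,w)$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that a type of a pair of points is prescribed for every two indices in a finite set, and that every three indices can be realized in $\m M$. Then the prescribed equalities form an equivalence relation which respects the other prescriptions. The quotient belongs to $\age(\m M)$, so the whole prescription is realized.

For (i), take as indices the elements of $D$ and the entries of the $v_a$. Keep the types within $D$ and among the $v_a$, and relate $v_a$ to $D$ as the members of $R_a$ are. A triple which avoids $D$ is realized already. Any other triple involves at most two tuples $v_a,v_b$, and is realized because $\tp(v_a,v_b)\in S(R_a,R_b)$. By homogeneity the prescription can be realized with $D$ in its original position. The last assertion follows from (H).

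In (ii) one inclusion is clear. For the other, let $t$ belong to the right-hand side. Prescribe the type $t$ for $(v',w')$, and relate $v'$ and $w'$ to $DD'$ as $v$ and $w$ are. A triple with at most one index in $DD'$ is realized by the choice of $t$. The remaining triples are realized using $v$ or $w$.
\end{proof}

By Lemma \ref{lem:triangles}(i), (H) and back-and-forth, two sorts with $S(R)=S(R')$ are \emph{isomorphic}: some bijection between them preserves the types of pairs. In particular there are finitely many sorts of $k$-tuples up to isomorphism.

\begin{defin}
Let $P$ be a sort over $F$. A sort $\rho\subseteq P$ over a finite set $D\supseteq F$ is \emph{full} if $S(\rho)=S(P)$. A point $d$ \emph{blocks} $v\in P$ if $S(P)\not\subseteq S_d(v,v)$. A set or sequence blocks $v$ if one of its members does.
\end{defin}

Whether $d$ blocks $v$ depends only on $\tp(d,v)$. By Lemma \ref{lem:triangles}(ii), the sort $G_Dv$ is full if and only if $D$ does not block $v$. When we speak of blocking a face $v_J$, the ambient sort is $P_J$.

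\begin{lem}\label{lem:pairs}
A point $d$ blocks $v_J$ if and only if it blocks $v_I$ for some $I\subseteq J$ with $1\leq|I|\leq 2$.
\end{lem}

\begin{proof}
We may assume $J=[k]$. Every type in $S(P_I)$ is the restriction of one in $S(P)$. Hence, if $d$ does not block $v$, it blocks no face of $v$.

Conversely, suppose that $d$ blocks no $v_I$ with $|I|\leq2$, and let $t\in S(P)$. Prescribe the type $t$ for $(v',w')$, and relate both tuples to $d$ as $v$ is. A triple which omits $d$ is realized. In any other triple, the entries of $v'$ and $w'$ have their positions in a set $I$ with $|I|\leq2$. That triple is realized because the restriction of $t$ lies in $S(P_I)\subseteq S_d(v_I,v_I)$. So $t\in S_d(v,v)$.
\end{proof}

\section{Local Colourings}\label{section:local}

In this section we isolate the combinatorial statement which yields a finite language. Here $\m M$ is any homogeneous structure in a finite binary language. All colourings have finitely many colours. Let $\J_k$ be the family of nonempty subsets of $[k]$ with at most four elements.

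\begin{defin}
Let $R$ be a sort of $k$-tuples. A colouring $\chi$ is \emph{$d$-local} on a set $B\subseteq R$ if there are labellings $\ell_J:R_J\to[d]$, for $J\in\J_k$, and a function $\varphi$ such that
\[
\chi(v)=\varphi\big((\ell_J(v_J))_{J\in\J_k}\big)\quad\text{for all }v\in B.
\]
The sort $R$ is \emph{local} if there is $d$ such that, for every colouring $\chi$ of $R$, every finite subset of $R$ has a copy on which $\chi$ is $d$-local.
\end{defin}

The \emph{degree} $\deg R$ is the least $d$ such that, for every colouring of $R$, every finite subset of $R$ has a copy with at most $d$ colours. A local sort has finite degree. Locality and degree are invariant under isomorphism of sorts. By compactness, the degrees of the sorts over $\emptyset$ are the Ramsey degrees in $\age(\m M)$.

The group $G_D$ acts by translation on the colourings of any $G_D$-invariant set of tuples. A \emph{flow over $D$} is a nonempty closed invariant subset of a finite product of such spaces of colourings. Every flow contains a minimal one.

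Suppose that each point of a minimal flow over $D$ colours a sort $R$ over $D$, by listing the values of some of its components at $v$ and at faces of $v$. Then:

\begin{enumerate}
\item[(F)] The set of colours used on $R$ is the same at all points of the flow, and it has at most $\deg R$ elements.
\end{enumerate}

Indeed, omitting a colour is a closed invariant condition, and by compactness some point uses at most $\deg R$ colours. In the same way, being $d$-local on all of $R$ is a closed invariant condition. If $R$ is local with constant $d$, this condition holds at some point of the minimal flow, and hence at every point.

\begin{defin}
Let $R$ have finite degree. A colouring $\theta:R\to[\deg R]$ is \emph{saturated} if there is a finite $B\subseteq R$ such that $\theta$ takes all its $\deg R$ values on every copy of $B$.
\end{defin}

Saturated colourings exist. By the minimality of $\deg R$, some colouring takes at least $\deg R$ values on every copy of some finite set, and we pass to a minimal flow in its orbit closure. Saturation is inherited by the points of the orbit closure. It is also inherited by the restriction to a sort $R'\subseteq R$ isomorphic to $R$.

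\begin{lem}\label{lem:saturated}
Let $R$ be a local sort of $k$-tuples over $D$. Consider a point of a minimal flow over $D$ which provides a colouring $\chi$ of $R$ and saturated colourings $\lambda_J$ of $R_J$, for $J\in\J_k$. Then $\chi(v)$ is a function of $(\lambda_J(v_J))_{J\in\J_k}$.
\end{lem}

\begin{proof}
Let $z$ be the point. As noted above, there are labellings $\ell_J$ which determine $\chi$ on all of $R$. Choose $(z',\ell')$ in a minimal flow inside the orbit closure of $(z,\ell)$. The $\ell'_J$ still determine $\chi'$. By (F), the colouring $(\lambda'_J,\ell'_J)$ takes at most $\deg R_J$ values, while $\lambda'_J$ alone takes that many. Hence $\ell'_J$ is a function of $\lambda'_J$, and the conclusion holds at $z'$. By (F), the set of pairs $\big((\lambda_J(v_J))_J,\chi(v)\big)$ is the same at $z$ as at $z'$.
\end{proof}

\begin{thm}\label{thm:criterion}
If all sorts over $\emptyset$ are local, then $\m M$ satisfies the conclusion of Theorem \ref{thm:main}.
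\end{thm}

\begin{proof}
All Ramsey degrees are finite, so Theorem \ref{thm:zucker} provides $\m M^*$. For a sort $R$ over $\emptyset$, let $\theta_R(v)$ be the $\aut(\m M^*)$-orbit of $v$. By the Ramsey property, $\deg R$ is at most the number of values of $\theta_R$. By the expansion property, all these values occur on every copy of some finite set. Thus $\theta_R$ is saturated.

Apply Lemma \ref{lem:saturated} to a point of a minimal flow in the orbit closure of $\big(\theta_R,(\theta_{R_J})_{J\in\J_k}\big)$. Every value of $\theta_R$ still occurs at that point, accompanied by the same values on the faces. So the $\aut(\m M^*)$-orbit of a tuple is determined by the orbits of its faces of length at most four.

Expand $\m M$ by one relation for each $\aut(\m M^*)$-orbit of tuples of length at most four. There are finitely many of these, by precompactness. The resulting structure has the same finite partial isomorphisms as $\m M^*$. It is therefore homogeneous and Ramsey, and it has the expansion property.
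\end{proof}

\section{A Ramsey Lemma for Monoid Actions}

The next lemma is a dynamical form of the Hales--Jewett theorem. Its proof is the idempotent argument of Furstenberg and Katznelson \cite{FK}. We include it because we need the variable to come first, as in the lemma of Carlson and Simpson \cite{CS}.

Let a monoid $W$ act on the right, by continuous maps, on a compact Hausdorff space $\Omega$. The action is \emph{minimal} if $YW$ is dense for every $Y\in\Omega$.

\begin{lem}\label{lem:recurrence}
Suppose that the action is minimal. Let $x=(x_1,\ldots,x_m)\in W^m$, and let $E\subseteq W^m$ be the monoid generated by $x$ and the constant tuples. For every $Y\in\Omega$ and every nonempty open $V\subseteq\Omega$, there is $r\in E$ such that $Yx_ir_i\in V$ for all $i$.
\end{lem}

\begin{proof}
Let $\overline W$ be the closure of the image of $W$ in $\Omega^\Omega$, and let $\overline E$ be the closure of the image of $E$ in $\overline W^m$. These are compact semigroups in which each map $q\mapsto pq$ is continuous. By the Ellis--Numakura lemma, each of their nonempty closed subsemigroups contains an idempotent.

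Let $I$ be a minimal closed right ideal of $\overline W$. By minimality $YI=\Omega$, so there is $p\in I$ with $Yp=Y$. The tuple $\bar p=(p,\ldots,p)$ lies in $\overline E$. The closed right ideal $\bar px\overline E$ of $\overline E$ contains an idempotent $e=\bar pxq$, with $q\in\overline E$. Each $e_i$ is an idempotent of $I$, so $I=e_i\overline W$ and $e_ip=p$. Therefore
\[
Yx_iq_ip=Ypx_iq_ip=Ye_ip=Y\qquad\text{for all } i.
\]
Choose $w\in W$ with $Yw\in V$. Any $r\in E$ close enough to $(q_ipw)_i\in\overline E$ is as required.
\end{proof}

\section{Blocking Sequences}\label{section:blocking}

In this section and the next, $\age(\m M)$ is defined by forbidden triangles. Call a sort $P$ \emph{finitely blocked} if there is a finite set $D$ such that every finite subset of $P$ has a copy all of whose members are blocked by $D$. This case will be easy. Here we treat a sort $P$ over $F$ which has more than one element and is not finitely blocked.

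We begin by choosing a sort from which the blocking points will be drawn. If $v\in P$, then $\{v\}$ is not full, so some entry of $v$ blocks $v$. Consider all triples $(F',Q,P')$ in which $F'\supseteq F$ is finite, $P'\subseteq P$ is a full sort over $F'$, and $Q\subseteq M$ is a sort over $F'$ some member of which blocks some member of $P'$. Choose one that minimizes $|S(Q)|+|S(Q,P')|$.

We replace $(F,P)$ by $(F',P')$. This changes neither the isomorphism type of $P$ nor the meaning of blocking, and $P$ is still not finitely blocked. We then say that $(F,Q,P)$ is \emph{reduced}. The minimal choice gives the following.

\begin{enumerate}
\item[(M)] Suppose that $c\in Q$ blocks $v\in P$ and that the finite set $D\supseteq F$ does not. Then $S(G_Dc)=S(Q)$ and $S(G_Dc,G_Dv)=S(Q,P)$.
\end{enumerate}

Let $D\subseteq D^+$ be finite, and let $R_a^+\subseteq R_a$ be sorts over $D^+$ and over $D$ respectively. We call the finite family $(R_a^+)$ a \emph{faithful refinement} of $(R_a)$ if $S(R_a^+,R_b^+)=S(R_a,R_b)$ for all $a,b$.

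\begin{lem}\label{lem:extension}
Suppose that $F\subseteq D$ and that $\rho\subseteq P$ is a full sort over $D$. Every faithful refinement of $(R_a)$ over $D^+$ extends to a faithful refinement of the family enlarged by $\rho$.
\end{lem}

\begin{proof}
Since $P$ is not finitely blocked, there is a finite $N\subseteq P$ every copy of which has a member not blocked by $D^+$. Since $\rho$ is full, we may take $N\subseteq\rho$. For each $w\in N$, each $a$ and each $t\in S(\rho,R_a)$, choose $u_{w,a,t}\in R_a$ with $\tp(w,u_{w,a,t})=t$.

By Lemma \ref{lem:triangles}(i), some $g\in G_D$ sends every $u_{w,a,t}$ into $R_a^+$. Choose $w\in N$ such that $D^+$ does not block $gw$, and let $\rho^+=G_{D^+}gw$. Then $\rho^+$ is full, and the tuples $gu_{w,a,t}$ show that $S(\rho^+,R_a^+)=S(\rho,R_a)$.
\end{proof}

An \emph{event} is a triple $(h,c,\sigma)$, where $h$ is a finite sequence in $Q$, $c\in Q$, and $\sigma\subseteq P$ is a sort over $Fh$. Suppose that a sequence $(c_1,\ldots,c_n)$ in $Q$ blocks $v\in P$, and that $c_t$ is the first term to do so. The \emph{event of $v$} along this sequence is
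\[
\big((c_1,\ldots,c_{t-1}),\ c_t,\ G_{Fc_1\ldots c_{t-1}}v\big).
\]

\begin{thm}\label{thm:events}
Let $(F,Q,P)$ be reduced, let $Y$ be a colouring of the events and let $B\subseteq P$ be finite. There are a copy $B'$ of $B$ and a finite sequence in $Q$ which blocks every member of $B'$, such that the events of the members of $B'$ all have the same colour.
\end{thm}

To prove this we introduce a monoid which acts on the colourings of events. A \emph{frame} is a triple $w=(h,\iota,\rho)$ such that:
\begin{itemize}
\item $h$ is a finite sequence in $Q$;
\item $\iota:Q\to Q$ preserves the types of pairs, and its image lies in a single sort $Q_w$ over $Fh$;
\item $\rho\subseteq P$ is a full sort over $Fh$, and $S(Q_w,\rho)=S(Q,P)$.
\end{itemize}
Note that $S(Q_w)=S(Q)$. Lemma \ref{lem:triangles}(i) and (H) therefore give:

\begin{enumerate}
\item[(E)] For all finite $C\subseteq Q$ and $A\subseteq P$, some $g\in G_F$ agrees with $\iota$ on $C$ and sends $A$ into $\rho$.
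\end{enumerate}

Let $h'$ be a finite sequence in $Q$ and let $\sigma=G_{Fh'}u\subseteq P$. Put
\[
w*\sigma=\{v\in\rho:\tp(\iota d,v)=\tp(d,u)\text{ for every term } d\text{ of }h'\}.
\]
This set is nonempty by (E), so it is a sort over $Fh\,\iota(h')$. We define the product of $w$ with a frame $w'=(h',\iota',\rho')$ by
\[
ww'=\big(h\,\iota(h'),\ \iota\circ\iota',\ w*\rho'\big).
\]

Let $w_1=(h,\iota,\rho_1)$ and $w_2=(h,\iota,\rho_2)$ be frames with the same first two components, and let $\sigma_1,\sigma_2\subseteq P$ be sorts over $Fh'$. By Lemma \ref{lem:triangles}(ii),
\begin{equation}\label{eq:product}
S(w_1*\sigma_1,\ w_2*\sigma_2)=S(\rho_1,\rho_2)\cap S(\sigma_1,\sigma_2).
\end{equation}
In particular $w*\rho'$ is full. The image of $\iota\circ\iota'$ lies in a single sort $Q_{ww'}$ over $Fh\,\iota(h')$, and the same lemma gives
\[
S(Q_{ww'},w*\rho')=S(Q_w,\rho)\cap S(Q_{w'},\rho')=S(Q,P).
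\]
So $ww'$ is a frame. The definitions give $(ww')*\sigma=w*(w'*\sigma)$, so the frames form a monoid $W$, with identity $(\emptyset,\mathrm{id},P)$. It acts continuously on the right on the colourings of events, by
\[
(Yw)(h',c,\sigma)=Y\big(h\,\iota(h'),\ \iota c,\ w*\sigma\big).
\]

\begin{proof}[Proof of Theorem \ref{thm:events}]
Let $\Omega$ be a minimal nonempty closed $W$-invariant subset of the closure of $YW$. Fix $c_0\in Q$, and choose a colour $\Phi$ such that the open set
\[
V=\{Y'\in\Omega: Y'(\emptyset,c_0,P)=\Phi\}
\]
is nonempty.

A \emph{placement} is a pair $(h,B')$, where $h$ is a finite sequence in $Q$ and $B'$ is a copy of $B$. It is \emph{good} for a colouring if the event of every member of $B'$ blocked by $h$ has colour $\Phi$. Fix $Y_0\in\Omega$. The placement $(\emptyset,B)$ is good for $Y_0$. Among the placements good for $Y_0$, choose one, $(h,B')$, in which as many members of $B'$ as possible are blocked. We claim that they all are.

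Suppose not. Let $U$ be the set of members of $B'$ not blocked by $h$. Every member of $P$ is blocked by some member of $Q$, so we can choose $c\in Q$ which blocks a member of $U$. Let $v_1,\ldots,v_m$ be all the members of $U$ blocked by $c$, and put
\[
Q'=G_{Fh}c,\qquad \rho_i=G_{Fh}v_i.
\]
By (M) there is an isomorphism $\iota:Q\to Q'$, and each $x_i=(h,\iota,\rho_i)$ is a frame.

Let $E$ be the monoid generated by $x=(x_1,\ldots,x_m)$ and the constant tuples. By Lemma \ref{lem:recurrence}, there is $r\in E$ with $Y_0x_ir_i\in V$ for all $i$. The frames in a member of $E$ share their first two components, so we can write
\[
x_ir_i=(h^+,\iota^+,\rho_i^+).
\]
Here $h^+$ extends $h$ and $\rho_i^+\subseteq\rho_i$. Let $c^+=\iota^+c_0$, and let $Q^+\subseteq Q'$ be its sort over $Fh^+$. By the choice of $r$,
\begin{equation}\label{eq:colour}
Y_0(h^+,c^+,\rho_i^+)=\Phi\qquad\text{for all }i.
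\end{equation}

We compute $S(\rho_i^+,\rho_j^+)$ by applying \eqref{eq:product} to the factors of $xr$. Each factor $x$ contributes $S(\rho_i,\rho_j)$ to the intersection, and each constant factor contributes $S(P)$. Hence $S(\rho_i^+,\rho_j^+)=S(\rho_i,\rho_j)$. Since $x_i$ and $x_ir_i$ are frames, it follows that $(Q^+,\rho_1^+,\ldots,\rho_m^+)$ is a faithful refinement of $(Q',\rho_1,\ldots,\rho_m)$.

By Lemma \ref{lem:extension}, we can extend this refinement to the sorts $G_{Fh}u$ of the remaining members $u$ of $U$. Lemma \ref{lem:triangles}(i) now gives $g\in G_{Fh}$ such that $gc\in Q^+$, $gv_i\in\rho_i^+$ for all $i$, and $h^+$ blocks no member of $gU$. After composing with an element of $G_{Fh^+}$, we may assume that $gc=c^+$.

Consider the placement $(h^+c^+,gB')$. The members blocked by $h$ keep their events, because $g$ fixes $Fh$. The other blocked members are exactly $gv_1,\ldots,gv_m$, and their events are those in \eqref{eq:colour}. So this placement is good for $Y_0$ and has more blocked members. This contradiction proves the claim.

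The goodness of $(h,B')$ depends on finitely many values of $Y_0$. It is therefore good for $Yw$ for some frame $w=(h_0,\iota_0,\rho_0)$. By (E), choose $g\in G_F$ which agrees with $\iota_0$ on $h$ and sends $B'$ into $\rho_0$. Since $\rho_0$ is full, $h_0$ blocks no member of $gB'$. So the placement $(h_0\,\iota_0(h),gB')$ is good for $Y$, and all members of $gB'$ are blocked.
\end{proof}

\section{Forbidden Triangles}\label{section:main}

By Theorem \ref{thm:criterion}, the following statement implies Theorem \ref{thm:main}.

\begin{thm}\label{thm:local}
If $\age(\m M)$ is defined by forbidden triangles, then every sort is local.
\end{thm}

\begin{proof}
Let $P$ be a sort of $k$-tuples over $F$. We use induction on $k$, and for fixed $k$ on $|S(P)|$. The sorts covered by the induction hypothesis fall into finitely many isomorphism classes. Let $d_0\geq1$ bound their degrees and their locality constants. A sort with one element is local, so assume $|P|>1$.

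\medskip
\noindent\emph{Case 1: $P$ is finitely blocked.} Let $D\supseteq F$ witness this, and let $P^1,\ldots,P^s$ be the sorts over $D$ inside $P$ which are not full. They are local by induction.

Given a colouring $\chi$ of $P$, choose $\chi'$ in a minimal flow over $D$ inside the orbit closure of $\chi$. Then $\chi'$ is $d_0$-local on each $P^a$, with labellings $\ell^a_J$. Label $u\in P_J$ by its sort over $D$ and by those values $\ell^a_J(u)$ which are defined. The sort of $v\in P$ over $D$ is determined by the sorts of its entries. So these labels determine $\chi'$ on $P^1\cup\dots\cup P^s$, and their number is bounded independently of $\chi$.

Every finite subset of $P$ has a copy in this union, and on that copy $\chi'$ agrees with a translate of $\chi$. Hence $P$ is local.

\medskip
\noindent\emph{Case 2: $P$ is not finitely blocked.} We may assume that $(F,Q,P)$ is reduced. Let $\chi$ be a colouring of $P$ and let $B\subseteq P$ be finite and nonempty. For each $J\in\J_k$ other than $[k]$, choose a saturated colouring $\theta_J$ of $P_J$. If $[k]\in\J_k$, let $\theta_{[k]}$ be constant.

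\smallskip
\emph{A tree of flows.} For each finite sequence $h$ in $Q$ we define a minimal flow $Z_h$ over $Fh$. Its points have the form $(\chi',\theta',\eta^1,\ldots,\eta^{|h|})$, where $\theta'$ and each $\eta^t$ are families of colourings $P_J\to[d_0]$, indexed by $J\in\J_k$.

Let $Z_\emptyset$ be a minimal flow in the $G_F$-orbit closure of $(\chi,\theta)$. Suppose that $Z_h$ is defined and that $c\in Q$. Every sort over $Fhc$ inside $P_J$ which is not full is covered by the induction hypothesis. So we can choose colourings $\eta_J:P_J\to[d_0]$ which are saturated on each of these sorts. Let $Z_{hc}$ be a minimal flow over $Fhc$ contained in
\[
Z_h\times\overline{G_{Fhc}\,\eta}.
\]

\smallskip
\emph{A colouring of the events.} Let $(h,c,\rho)$ be an event. If $\rho$ is not full, put $Y(h,c,\rho)=\emptyset$. Otherwise take a point of $Z_{hc}$, with first components $\chi',\theta'$ and last component $\eta'$. For $v\in\rho$ blocked by $c$, and for $J\in\J_k$, put
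\[
\lambda_J(v)=
\begin{cases}
\eta'_J(v_J)&\text{if $c$ blocks $v_J$,}\\
\theta'_J(v_J)&\text{otherwise.}
\end{cases}
\]
Then let
\[
Y(h,c,\rho)=\Big\{\big(\tp(c,v),\ (\lambda_J(v))_{J\in\J_k},\ \chi'(v)\big): v\in\rho\text{ is blocked by }c\Big\}.
\]
By (F) this set does not depend on the chosen point. The map $Y$ takes finitely many values.

We claim that, in the set $Y(h,c,\rho)$, the third coordinate is a function of the first two. The first coordinate determines the sort $R=G_{Fhc}v\subseteq\rho$. This sort is not full, so it is local. If $c$ blocks $v_J$, then $R_J$ is not full in $P_J$, and $\eta'_J$ is saturated on $R_J$. If $c$ does not block $v_J$, then $J\neq[k]$, and $h$ does not block $v_J$ either, by Lemma \ref{lem:pairs}. In that case $R_J$ is full in $P_J$, and $\theta'_J$ is saturated on $R_J$. The claim now follows from Lemma \ref{lem:saturated}.

\smallskip
\emph{The labels.} Theorem \ref{thm:events} gives a copy $B'$ of $B$ and a sequence $(c_1,\ldots,c_n)$ which blocks all its members, such that their events have a common colour $\Phi$. We regard $\Phi$ as a function, as in the claim. Choose
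\[
(\chi',\theta',\eta^1,\ldots,\eta^n)\in Z_{c_1\ldots c_n}.
\]
Its initial segment ending in $\eta^t$ belongs to $Z_{c_1\ldots c_t}$.

For a face $u\in P_J$, let $t(u)$ be the least $t$ such that $c_t$ blocks $u$, and let $t(u)=\infty$ if there is none. For $J\in\J_k$, label $u$ by
\[
\ell_J(u)=
\begin{cases}
\big(\theta'_J(u),\ \eta_J^{t(u)}(u),\ \tp(c_{t(u)},u)\big)&\text{if }t(u)<\infty,\\
\theta'_J(u)&\text{otherwise.}
\end{cases}
\]
The number $t(u)$ itself is not recorded. Hence the number of labels is bounded independently of $\chi$ and $B$.

Let $v\in B'$, $t=t(v)$ and $c=c_t$. We show how to recover $\chi'(v)$ from the labels of the faces of $v$. Call a set $I\subseteq[k]$ \emph{small} if $1\leq|I|\leq2$. By Lemma \ref{lem:pairs}, for every nonempty $J\subseteq[k]$,
\[
t(v_J)=\min\{t(v_I): I\subseteq J\text{ is small}\}.
\]
So a small set $I$ satisfies $t(v_I)=t$ if and only if, for every small $I'$, the number $t(v_{I\cup I'})$ is finite and $c_{t(v_{I\cup I'})}$ blocks $v_I$. Since $|I\cup I'|\leq4$, and since blocking depends only on types, this condition can be read off from the labels. Take the first such $I$ in a fixed ordering of the small sets.

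For each $i\in[k]$ we have $t(v_{I\cup\{i\}})=t$, so the label of this face gives $\tp(c,v_i)$. Thus the labels determine $\tp(c,v)$, and with it the faces of $v$ that $c$ blocks. If $c$ blocks $v_J$, then $t(v_J)=t$, and the label of $v_J$ contains $\eta^t_J(v_J)$. In every case it contains $\theta'_J(v_J)$. So the labels determine all the $\lambda_J(v)$ for the event of $v$, and hence they determine
\[
\chi'(v)=\Phi\big(\tp(c,v),(\lambda_J(v))_J\big).
\]
Finally, $\chi'$ agrees on $B'$ with a $G_F$-translate of $\chi$. So $P$ is local.
\end{proof}

\section{Henson Constraints}

Theorem \ref{thm:henson} is deduced from Theorem \ref{thm:local} by the partite construction of Ne\v{s}et\v{r}il and R\"odl \cite{NR}. We recall the form we need, with its proof. For a finite set $X$, an \emph{$X$-partite graph} is a finite graph with a map $\pi$ to $X$, called the projection, which takes distinct values on adjacent vertices. Copies are induced and respect projections.

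\begin{lem}[\cite{NR}]\label{lem:partite}
For every $X$-partite graph $\Pi$ and every $r$, there is an $X$-partite graph $\Pi'$ such that:
\begin{enumerate}[(i)]
\item every clique of $\Pi'$ has the same projection as some clique of $\Pi$;
\item for every $r$-colouring of the cliques of $\Pi'$, there is a copy of $\Pi$ in which the colour of a clique depends only on its projection.
\end{enumerate}
\end{lem}

\begin{proof}
By iteration, it is enough to obtain (i), together with (ii) for the cliques with one given projection $I$. Let $\Sigma\neq\emptyset$ be the set of these cliques in $\Pi$. By the Hales--Jewett theorem \cite{HJ}, choose $N$ such that every $r$-colouring of $\Sigma^N$ has a monochromatic combinatorial line.

Let $\Gamma$ have parts $\pi^{-1}(i)^N$ for $i\in I$, two vertices being adjacent when they are adjacent in every coordinate. Each word in $\Sigma^N$ gives a clique of $\Gamma$. Each line gives a copy of $\pi^{-1}(I)$ in $\Gamma$, whose cliques with projection $I$ are the words of the line. For each line, extend this copy to a copy of $\Pi$ using new vertices, and add no other edges. Every clique of the resulting graph lies in $\Gamma$ or in one of these copies of $\Pi$, which gives (i). A monochromatic line gives the required copy.
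\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:henson}]
Let $\K$ be the class in question. To amalgamate two one-point extensions in $\K$, take a strong amalgam in $\K_0$ and redefine the new pair so that it is not in $H$. No $H$-clique then contains both new points. So $\K$ is an amalgamation class. Let $\m M$ be its limit. By Theorem \ref{thm:criterion}, it suffices to show that every sort $P\subseteq M^k$ over $\emptyset$ is local.

The type of the members of $P$ also defines a sort in the limit of $\K_0$. By Theorem \ref{thm:local} that sort is local, say with constant $d$. Let $B\subseteq P$ be finite and let $\chi$ be an $r$-colouring of $P$. By compactness there is $\m C_0\in\K_0$ such that every $r$-colouring of the tuples of this type in $\m C_0$ is $d$-local on some copy of $B$.

Let $\Pi$ be the $C_0$-partite graph which is a disjoint union of cliques, one projecting onto the set of entries of each copy of $B$ in $\m C_0$. Take $\Pi'$ from Lemma \ref{lem:partite}, for $(r+1)^{|C_0|^k}$ colours.

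Using strong amalgamation to duplicate vertices of $\m C_0$ one at a time, we obtain a member of $\K_0$ on the vertex set of $\Pi'$ in which every vertex, and every pair with distinct projections, has the type of its projection. Now redefine the non-adjacent pairs one at a time, so that none of them is in $H$. Call the result $\m C$.

An $H$-clique in $\m C$ is a clique of $\Pi'$, and it is isomorphic to its projection. By (i) it embeds in the structure on the entries of $B$, which belongs to $\K$. Hence $\m C\in\K$, and we may assume that $\m C\subseteq\m M$.

Colour each clique of $\Pi'$ by the partial function on $C_0^k$ which sends $\pi(v)$ to $\chi(v)$, for the tuples $v\in P$ with entries in the clique. By (ii), there is a copy of $\Pi$ in which $\chi(v)$ depends only on $\pi(v)$, for tuples $v$ inside cliques. This defines a partial colouring of tuples in $\m C_0$, which we extend arbitrarily. It is $d$-local on some copy of $B$. That copy lifts to a clique of the chosen copy of $\Pi$, and $\chi$ is $d$-local on the lift.
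\end{proof}

\section{Conclusion}\label{section:conclusion}

Theorem \ref{thm:zucker} turns our results into a description of universal minimal flows.

\begin{cor}
Let $\m M$ be as in Theorem \ref{thm:main} or Theorem \ref{thm:henson}. Then the universal minimal flow of $\aut(\m M)$ is a closed invariant subset of $[d]^{M^4}$ for some finite $d$. In particular it is metrizable.
\end{cor}

Three questions remain.

The first is the question of \cite{BHK} for arbitrary binary structures. Our proof depends on Lemma \ref{lem:triangles}, above all through the identity \eqref{eq:product}. That identity guarantees that the parameters inserted by Lemma \ref{lem:recurrence} impose no new restriction between two sorts. A forbidden structure with four vertices can involve an old parameter, a new parameter and a point from each sort, and then we have no such guarantee.

The second is whether the expansions in Theorem \ref{thm:main} can be chosen finitely bounded. This is a case of a question of Mottet and Pinsker \cite{MP}, and it is what the decidability results of \cite{BPT} require. Our argument bounds the arity of the new relations, but not the size of their forbidden configurations.

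The third is whether arity four can be lowered to two, as in all the expansions of \cite{JLNW}. Faces of length four were used only to decide which of two pairs is blocked first.

\end{document}
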